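\documentclass{amsart}
\usepackage{a4wide,amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\newcommand{\e}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\ffi}{\varphi}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}

\title{The sharp stability threshold for planar Cahn-Hilliard fronts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how localized a perturbation must be for the planar front of the Cahn-Hilliard equation in $\R^d$, $d\ge2$, to be stable. If $p\le 3d$, every perturbation which is small in $L^p\cap L^\infty$ relaxes, up to a local shift, at an algebraic rate. If $p>3d$, the front is non-linearly unstable, although it minimizes the energy: for an open and dense set of perturbations the solution leaves a fixed neighborhood of the family of fronts. In terms of pointwise decay, the threshold is $|x|^{-1/3}$. Stability is obtained from $L^\infty$ estimates in coordinates attached to the front. The instability is of Mullins-Sekerka type, and is proved through relations between a relative energy, its dissipation and the $\dot H^{-1}$ distance.

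\vskip5pt\noindent
\textsc{Keywords.} Cahn-Hilliard equation, gradient flow, stability, Mullins-Sekerka instability
\vskip5pt\noindent
\textsc{AMS subject classifications.} 35K30, 35K55, 35B35, 35B40
\end{abstract}
\maketitle

\section{Introduction}

We study the Cahn-Hilliard equation in the whole space $\R^d$, $d\ge 2$,
\begin{equation}\label{CH}
u_t=\Delta\mu,\qquad \mu:=-\Delta u+G'(u),\qquad u(0)=u_0,
\end{equation}
with $G(u):=\frac14(1-u^2)^2$. It is the $\dot H^{-1}$ gradient flow of $\int\frac12|\nabla u|^2+G(u)\ud x$. Write $x=(x',z)\in\R^{d-1}\times\R$. The planar fronts, or \emph{kinks},
\[
v_c(z):=v(z-c),\qquad v(z):=\tanh(z/\sqrt2),\qquad c\in\R,
\]
are stationary solutions and minimize the energy under compactly supported perturbations. They are known to be stable under perturbations which are small and sufficiently localized. Our aim is to find out how much localization is needed. We show that some is necessary, and that the critical amount is far weaker than integrability or finiteness of the energy.

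A slowly decaying perturbation can deposit a large mass on the front and so move distant parts of it by different amounts. We therefore allow the shift to depend on the location, and measure the distance to the kinks by
\begin{equation}\label{dist}
\dist(u):=\sup_{x'\in\R^{d-1}}\ \inf_{c\in\R}\ \|u-v_c\|_{L^\infty(B_1(x')\times\R)} .
\end{equation}
Since $\dist(u)\le\inf_c\|u-v_c\|_{L^\infty}$, instability with respect to \eqref{dist} implies orbital instability in the usual sense. Let $\mathcal X_p$ be the space of continuous functions in $L^p(\R^d)$ which vanish at infinity, with the norm $\|\cdot\|_{L^p}+\|\cdot\|_{L^\infty}$. Our main result is the following dichotomy.

\begin{theorem}\label{main}
Let $d\ge2$ and $1\le p\le\infty$.
\begin{itemize}
\item[(i)] If $p\le 3d$ and $\|u_0-v\|_{\mathcal X_p}$ is small enough, then the solution of \eqref{CH} is global and
\[
\dist(u(t))\les(1+t)^{-\frac19}\|u_0-v\|_{\mathcal X_p}\qquad\text{for all }t\ge0 .
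\]
\item[(ii)] If $p>3d$, there are $\eta_0=\eta_0(d,p)>0$ and an open and dense set $\mathcal U\subset\mathcal X_p$ such that, whenever $u_0-v\in\mathcal U$, the solution satisfies $\dist(u(t))>\eta_0$ at some time $t$.
\end{itemize}
\end{theorem}

Both parts come from more precise statements. For $0<\alpha<1$ we use the norm
\[
\|f\|_{(\alpha)}:=\sup_{\tau\ge0}\,(1+\tau)^{\frac\alpha2}\|e^{\tau\Delta}f\|_{L^\infty}.
\]
It is controlled by $\|f\|_{L^{d/\alpha}}+\|f\|_{L^\infty}$, and also by $\|(1+|z|)^\alpha f\|_{L^\infty}$. In particular it requires no decay along the front.

\begin{theorem}\label{stab}
Let $d\ge2$ and $\frac13\le\alpha<1$. If $\delta:=\|u_0-v\|_{(\alpha)}$ is small enough, then the solution of \eqref{CH} is global. For $t\ge1$ its zero set is the graph $\{z=h(t,x')\}$ of a smooth function, and
\begin{equation}\label{rates}
\begin{aligned}
\Big\|u(t)-v\Big(\frac{z-h}{\sqrt{1+|\nabla h|^2}}\Big)\Big\|_{L^\infty}&\les\delta\,t^{-\frac\alpha2},
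&\qquad \|\nabla\mu(t)\|_{L^\infty}&\les\delta\,t^{-\frac{1+\alpha}2},\\
\|\nabla h(t)\|_{L^\infty}&\les\delta\,t^{-\frac\alpha3},
& \|h(t)\|_{L^\infty}&\les\delta\,t^{\frac{1-\alpha}2}.
\end{aligned}
\end{equation}
If $u_0$ is $\Z^{d-1}$-periodic in $x'$, the same holds for every $0<\alpha<1$, and in addition $\|u(t)-v_{c(t)}\|_{L^\infty}\les\delta\,t^{-\frac\alpha2}$ with $c(t):=h(t,0)$.
\end{theorem}

\begin{theorem}\label{instab}
Let $d\ge2$ and $0<\alpha<\frac13$. There is $\eta_0\in(0,\frac12)$ such that for every sufficiently large $R$ one can find $u_0\in v+\bigcap_kH^k(\R^d)$ with
\[
|u_0(x)-v(z)|\les R^{-\alpha}e^{-\frac{|x|}{2R}},
\]
whose solution satisfies $\dist(u(t))>\eta_0$ for some $0<t\le R^2$.
\end{theorem}

Hence smallness of $\|(1+|x|)^{\alpha}(u_0-v)\|_{L^\infty}$ guarantees stability if and only if $\alpha\ge\frac13$. On the strip $(\R^{d-1}/\Z^{d-1})\times\R$ there is no finite threshold: by Theorem \ref{stab}, the kink is orbitally stable there under small perturbations in $L^p\cap L^\infty$ for every $p<\infty$ and in every dimension.

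The exponent $\frac13$ can be explained heuristically. A perturbation of size $R^{-\alpha}$ on the scale $R$ survives for a time $R^2$. If it makes both phases supersaturated, it maintains across the front a gradient of $\mu$ of size $g=R^{-1-\alpha}$. By the mechanism found by Mullins and Sekerka \cite{MS}, a corrugation of wave number $k$ then grows at the rate $k(g-\frac{\sqrt2}3k^2)$. The largest rate is of order $g^{3/2}$, so the total amplification is $\exp(cR^{(1-3\alpha)/2})$. This is bounded in $R$ exactly when $\alpha\ge\frac13$.

In both regimes the displacement of the front may be much larger than its width, so that one cannot linearize around a fixed kink. To prove Theorem \ref{stab} we flatten the zero set and subtract the first two terms of the classical inner expansion \cite{Pego}. We then assemble the height and the remainder into a single unknown, which solves the linearized equation with a quadratic source in divergence form. A linear estimate without logarithmic loss for the slope of the front allows us to reach the endpoint $\alpha=\frac13$.

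For Theorem \ref{instab} we use the three quantities of the relaxation method of Otto and Westdickenberg \cite{OW}, namely energy, dissipation and squared $\dot H^{-1}$ distance. We take them relative to a supersaturated solution. The relative energy can then be negative, and the relations between the three quantities force growth. The main point is the inequality \eqref{virial}, which holds with an almost optimal constant in a neighborhood of the kinks that does not shrink as $R\to\infty$. The final ODE argument is a variant of the logarithmic convexity and concavity methods \cite{AN,Le}. We do not describe the solution after it has left this neighborhood, and our $\eta_0$ degenerates as $p\downarrow3d$.

Let us compare with earlier work. On the line, stability of the kink for localized data goes back to \cite{BKT,CCO}. Optimal rates for order-one perturbations in $\dot H^{-1}$ or $L^1$ were obtained in \cite{OW,OSW}, and Kwon and Shim \cite{KS} recently treated small perturbations in $L^2$. Our starting point is the paper of De Luca, Goldman and Strani \cite{DGS}. They extended \cite{OW} to the strip for $d\le5$, for data close to a kink in $L^\infty$ with finite energy gap and finite $\dot H^{-1}$ distance. In $\R^d$ with $d\ge3$, Korvola, Kupiainen and Taskinen \cite{KKT} proved stability when $(1+|x|)^r|u_0-v|$ is small for some $r>d+1$. Howard \cite{H1,H2} treated small localized perturbations for $d\ge2$, as well as systems. These papers rest on the cubic dispersion relation, which reappears in Lemma \ref{low}, and for localized data they give finer asymptotics than \eqref{rates}. Relaxation to a plane for the sharp interface limit is studied in \cite{COW,OScW,SWW}.

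For bistable reaction-diffusion equations, planar fronts are stable under all small bounded perturbations. See de Rijk and van Winden \cite{RW}, who also combine $L^\infty$ estimates with coordinates following the front, and the references there. Theorem \ref{main} shows that this fails for \eqref{CH}, even up to local shifts. We are not aware of an earlier proof of such an instability for the Cahn-Hilliard kink.

\smallskip
The plan of the paper is the following.
\begin{itemize}
\item Section \ref{sec:prelim} collects facts on the kink and on the local theory.
\item Section \ref{sec:lin} contains the $L^\infty$ estimates for the linearized equation.
\item In Section \ref{sec:relax} we prove Theorem \ref{stab}.
\item In Section \ref{sec:inst} we prove Theorem \ref{instab} and deduce Theorem \ref{main}.
\end{itemize}

\medskip\noindent\textbf{Notation.}
The operators $\nabla'$ and $\Delta'$ act on $x'$, while a prime on a function of one variable denotes its derivative. We write $\|\cdot\|_q$ for the $L^q$ norm over the variables on which a function depends. The space $C^k$, $0\le k\le\infty$, consists of the functions whose derivatives up to order $k$ are continuous \emph{and bounded}. We set $\la t\ra:=2+t$. The constants $c$, $C$ and those implicit in $\les$, $\sim$ and $O(\cdot)$ depend only on $d$, $\alpha$ and the order of the derivatives involved.

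\section{Preliminaries}\label{sec:prelim}

Let $L_0:=-\partial_z^2+3v^2-1$ and $L:=L_0-\Delta'$. We have $\int v'=2$, and we set $m_0:=\int (v')^2$. From $v^2=1-\sqrt2v'$ one computes
\begin{equation}\label{ident}
L_0v'=0,\qquad L_0v^2=L_01=2-3\sqrt2\,v',\qquad L_0(z^2v')=-2(v'+2zv'').
\end{equation}
It is classical that $L_0\ge0$, that the bounded solutions of $L_0e=0$ are the multiples of $v'$, and that (see for instance \cite[Lemma 3.1]{OW})
\begin{equation}\label{coerc}
\int_\R(\ffi')^2+(3v^2-1)\ffi^2\ud z\ges\|\ffi\|_{H^1(\R)}^2\qquad\text{if }\int_\R\ffi\,v'\ud z=0 .
\end{equation}
We also need a counterpart for bounded functions.

\begin{lemma}\label{inv}
If $\sigma\in\mathbb C$ is small, $e\in C^1(\R)$, $e(0)=0$ and $(L_0+\sigma)e=g_0+g_1'$ with $g_0,g_1\in C^0(\R)$, then $\|e\|_{C^1}\les\|g_0\|_\infty+\|g_1\|_\infty$.
\end{lemma}
\begin{proof}
The term $\sigma e$ can be absorbed, so let $\sigma=0$. The equation reads
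\[
e-3\sqrt2(2-\partial_z^2)^{-1}(v'e)=(2-\partial_z^2)^{-1}(g_0+g_1').
\]
The operator on the left is a compact perturbation of the identity of $C^1$, and its kernel is spanned by $v'$. Since $v'(0)\ne0$, it is bounded below on $\{e(0)=0\}$.
\end{proof}

For bounded $u\in v+H^1(\R^d)$ the energy gap is
\[
\E(u):=\int\tfrac12|\nabla(u-v)|^2+G(u)-G(v)-G'(v)(u-v)\ud x .
\]
With $E_z(w):=\int_\R\frac12w_z^2+G(w)\ud z$, an integration by parts gives
\begin{equation}\label{gap}
\E(u)=\tfrac12\|\nabla'u\|_2^2+\int_{\R^{d-1}}E_z(u(x',\cdot))-E_z(v)\ud x'\ge0 .
\end{equation}

By a solution of \eqref{CH} we mean a mild solution, $u(t)=e^{-t\Delta^2}u_0+\int_0^t\Delta e^{-(t-\tau)\Delta^2}G'(u(\tau))\ud\tau$, which is bounded on compact time intervals. The following facts are standard. They follow from this formula and from the bound $Ct^{-k/4}$ for the $L^1$ norm of the $k$-th derivatives of the kernel of $e^{-t\Delta^2}$; compare \cite[Section 5]{DGS} and \cite[Section 3]{KKT}.

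\begin{lemma}\label{local}
For $u_0\in L^\infty$ there is a unique maximal solution. It can be continued as long as it stays bounded, depends continuously on $u_0\in L^\infty$, and is smooth in $t>0$ with values in every $C^k$. Moreover:
\begin{itemize}
\item[(a)] If $|u|\le2$ on $[0,T]$, then $\|u(t)\|_{C^k}\les1$ for $1\le t\le T$. If $u_0\in C^\infty$, this holds on $[0,T]$ with constants depending also on $\|u_0\|_{C^k}$.
\item[(b)] If $\|u_0-v\|_\infty$ is small, then $\|\nabla^k(u(t)-v)\|_\infty\les t^{-k/4}\|u_0-v\|_\infty$ for $0<t\le1$.
\item[(c)] If $u_0-v\in\bigcap_kH^k$, then $u-v$ is smooth in $t\ge0$ with values in every $H^k$, and $\frac{\ud}{\ud t}\E(u)=-\|\nabla\mu\|_2^2$.
\item[(d)] If a sequence of global solutions is uniformly bounded and the data converge locally uniformly, then the solutions converge locally uniformly in $\{t>0\}$ to the solution with the limiting datum.
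\end{itemize}
\end{lemma}

A finite loss of derivatives will be harmless, because for $\theta\in(0,1)$ and $k\ge m/\theta$
\begin{equation}\label{interp}
\|j\|_{C^m}\les\|j\|_\infty^{1-\theta}\|j\|_{C^k}^{\theta}.
\end{equation}

\section{The linear estimates}\label{sec:lin}

The linearization of \eqref{CH} at $v$ is $f_t=\Delta Lf$. The operator $\Delta L$ is a lower order perturbation of $-\Delta^2$, and generates an analytic semigroup on the bounded uniformly continuous functions. We split a function $f$ on $\R^d$ as
\begin{equation}\label{split}
f=-h\,v'+\frac{\Delta'h}{3\sqrt2}\,v^2+\psi,\qquad h:=-\sqrt2f(\cdot,0),
\end{equation}
so that $\psi(\cdot,0)=0$. The three terms represent a displacement of the front, the correction due to its curvature, and a remainder. We measure them by the seminorms
\[
X(f):=\|\nabla\psi\|_{C^5}+\|\nabla^3h\|_{C^5},\qquad Y(f):=\|\nabla h\|_\infty,\qquad Z(f):=\|\psi\|_\infty,
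\]
all of which are $\les\|f\|_{C^8}$. The goal of this section is the following result.

\begin{proposition}\label{linear}
There is $m\in\mathbb N$ such that the following holds for $0<\alpha<1$, $t\ge0$ and $F,j\in C^\infty$.
\begin{itemize}
\item[(i)] For $f=e^{t\Delta L}F$,
\[
\la t\ra^{\frac{1+\alpha}2}X(f)+\la t\ra^{\frac\alpha3}Y(f)+\la t\ra^{\frac\alpha2}Z(f)\les\|F\|_{(\alpha)}+\|F\|_{C^m}.
\]
\item[(ii)] For $f=e^{t\Delta L}\Div j$,
\[
X(f)\les\frac{\log\la t\ra}{\la t\ra}\|j\|_{C^m},\qquad
Y(f)\les\frac{\|j\|_\infty}{\la t\ra^{1/3}}+\frac{\|j\|_{C^m}}{\la t\ra},\qquad
Z(f)\les\frac{\|j\|_{C^m}}{\la t\ra^{1/2}}.
\]
\item[(iii)] If $F$ and $j$ are $\Z^{d-1}$-periodic in $x'$, then $Y(f)\les\la t\ra^{-1}\|F\|_{C^m}$ in {\rm(i)} and $Y(f)\les\la t\ra^{-1}\|j\|_{C^m}$ in {\rm(ii)}.
\end{itemize}
\end{proposition}

\subsection{Resolvent estimates}
A Fourier transform in $x'$, with dual variable $\xi$, turns $-\Delta L$ into
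\[
A_\sigma:=(\sigma-\partial_z^2)(L_0+\sigma),\qquad\sigma=|\xi|^2 .
\]
Let $\Sigma:=\{\lambda\ne0:|\arg\lambda|\le\frac{3\pi}4\}$. The operator $\lambda+A_\sigma:C^4(\R)\to C^0(\R)$ differs by the compact operator $3\sqrt2(\sigma-\partial_z^2)(v'\,\cdot)$ from the constant coefficient operator with symbol
\begin{equation}\label{symbol}
\lambda+(\sigma+k^2)(\sigma+k^2+2),\qquad k\in\R.
\end{equation}
If this symbol has no zero, the latter operator is inverted by an exponentially decaying kernel. In that case $\lambda+A_\sigma$ is Fredholm of index zero and its null functions decay exponentially.

\begin{lemma}\label{high}
Fix $c>0$ and $n\ge0$. For $\lambda\in\Sigma\cup\{0\}$ and $\sigma\ge0$ with $|\lambda|+\sigma\ge c$, the operator $\lambda+A_\sigma$ is invertible. The inverse and each of its $\sigma$-derivatives are bounded from $C^n$ to $C^{n+4}$ by a polynomial in $|\lambda|+\sigma$.
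\end{lemma}
\begin{proof}
The symbol \eqref{symbol} has no zero. Let $f$ be a null function and $\mu:=(L_0+\sigma)f$. Testing with the complex conjugate of $\mu$ gives
\[
\lambda\la f,(L_0+\sigma)f\ra_{L^2}+\|\mu'\|_2^2+\sigma\|\mu\|_2^2=0 .
\]
Since $L_0\ge0$ and $\lambda\notin(-\infty,0)$, we get $\mu=0$. Thus $\lambda f=0$ and $(L_0+\sigma)f=0$, so $f=0$. This proves invertibility, with uniform bounds on compact sets of parameters.

By scaling, $\partial_z^i(\lambda+(\sigma-\partial_z^2)^2)^{-1}$ has norm $\les(|\lambda|+\sigma^2)^{(i-4)/4}$ on $C^0$ for $i\le4$. For large $|\lambda|+\sigma$ the second order term $(\sigma-\partial_z^2)((3v^2-1)\,\cdot)$ is therefore handled by a Neumann series. Higher $z$-derivatives are obtained from the equation, and $\sigma$-derivatives from the resolvent identity.
\end{proof}

The next lemma describes the low frequencies. We allow complex $\sigma$ in order to use Cauchy's estimates later.

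\begin{lemma}\label{low}
There are $c_0,\rho_0\in(0,1)$ with the following property. Let $\lambda\in\Sigma$, $\sigma_0\ge0$ and $\sigma\in\mathbb C$ satisfy
\[
\rho:=(|\lambda|+\sigma_0)^{\frac12}\le\rho_0,\qquad|\sigma-\sigma_0|\le c_0\rho^2 .
\]
Then $\lambda+A_\sigma$ is invertible. For $F_0,F_1\in C^3(\R)$ write $f:=(\lambda+A_\sigma)^{-1}(F_0+F_1')$ as
\[
f=-hv'-\frac{\sigma h}{3\sqrt2}v^2+\psi,\qquad h\in\mathbb C,\quad\psi(0)=0,
\]
and let $\cB_n:=\rho^{-1}\|F_0\|_{C^n}+\|F_1\|_{C^n}$. Then
\begin{equation}\label{lowest}
(|\lambda|+\rho^3)|h|+\rho\|\psi\|_\infty\les\cB_0,\qquad\|\psi'\|_{C^5}\les\cB_3 .
\end{equation}
\end{lemma}
\begin{proof}
Let $\omega:=(\sigma+\lambda/2)^{1/2}$. If $c_0$ is small, then \eqref{symbol} has no zero and
\begin{equation}\label{disp}
\operatorname{Re}\omega\sim|\omega|\sim\rho,\qquad\big|\lambda+\tfrac{\sqrt2}3\sigma\omega\big|\ges|\lambda|+\rho^3 .
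\end{equation}
Indeed, for $\sigma=\sigma_0$ the numbers $\lambda$, $\omega$ and the positive reals lie in a common sector of opening $\frac{3\pi}4$, so that no cancellation occurs. Passing from $\sigma_0$ to $\sigma$ changes $\omega^2$ by at most $c_0\rho^2$, $\sigma\omega$ by $O(c_0\rho^3)$, and \eqref{symbol} by $O(c_0\rho^2(1+k^2))$.

By the Fredholm alternative it is now enough to prove \eqref{lowest} for any solution $f\in C^4$. Set
\[
\mu:=(L_0+\sigma)f,\qquad\cN:=\|\mu'\|_\infty+\rho\|\mu\|_\infty+(|\lambda|+\rho^3)|h| .
\]

\emph{Step 1: The relation between $f$ and $\mu$.} By \eqref{ident},
\begin{equation}\label{eqpsi}
(L_0+\sigma)\psi=\mu+\tfrac{\sqrt2}3\sigma h+\tfrac1{3\sqrt2}\sigma^2h\,v^2 .
\end{equation}
Lemma \ref{inv} gives $\rho\|\psi\|_\infty\les\cN$. Integrating \eqref{eqpsi} against $v'$ and using $\int\mu v'=2\mu(0)+O(\|\mu'\|_\infty)$, we obtain the Gibbs-Thomson relation
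\begin{equation}\label{GT}
\mu(0)+\tfrac{\sqrt2}3\sigma h=O(\cN).
\end{equation}
Let $\tilde\mu:=\mu-\mu(0)$ and $e:=\psi-\tilde\mu/2$. Then $e(0)=0$, and by \eqref{eqpsi} and \eqref{GT}
\[
(L_0+\sigma)e=\tfrac12\mu''+\tfrac3{\sqrt2}v'\tilde\mu-\tfrac\sigma2\tilde\mu+O(\cN)=(\tfrac12\mu')'+O(\cN).
\]
Hence $\|e\|_{C^1}\les\cN$ by Lemma \ref{inv}. Using $v^2=1-\sqrt2v'$ and \eqref{GT} again, we conclude that
\begin{equation}\label{fmu}
\|\psi'\|_\infty\les\cN,\qquad f=\tfrac12\mu-(1-\tfrac\sigma3)hv'+O(\cN).
\end{equation}

\emph{Step 2: The equation for $\mu$.} Inserting \eqref{fmu} into $\lambda f+(\sigma-\partial_z^2)\mu=F_0+F_1'$ yields
\[
(\omega^2-\partial_z^2)\mu=F_0+F_1'+\lambda(1-\tfrac\sigma3)hv'+O(\rho^2\cN).
\]
The Green function $\cG:=e^{-\omega|z|}/(2\omega)$ satisfies
\[
\rho^2\|\cG\|_1+\rho\|\cG'\|_1+\rho\|\cG\|_\infty+\|\cG'\|_\infty\les1,\qquad\omega\,(\cG*v')(0)=1+O(\rho),
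\]
and $\cG''$ is a measure of total variation $\les1$. Therefore
\[
\|\mu'\|_\infty+\rho\|\mu\|_\infty\les|\lambda h|+\cB_0+\rho\cN,\qquad\omega\mu(0)=\lambda h+O(\cB_0+\rho\cN).
\]
Together with \eqref{GT}, the second relation gives $(\lambda+\frac{\sqrt2}3\sigma\omega)h=O(\cB_0+\rho\cN)$. By \eqref{disp} we arrive at $\cN\les\cB_0+\rho\cN$, so $\cN\les\cB_0$ if $\rho_0$ is small. This proves the first estimate in \eqref{lowest}, as well as $\|\psi'\|_\infty+\|\mu'\|_\infty+\|\lambda f\|_\infty\les\cB_0$.

The remaining derivatives are bounded inductively by differentiating
\[
\mu''=\sigma\mu+\lambda f-F_0-F_1',\qquad
\psi'''=(3v^2-1+\sigma)\psi'+6vv'\psi-\mu'-\tfrac{\sqrt2}3\sigma^2h\,vv' .
\]
Here one uses $|\psi(z)|\le|z|\|\psi'\|_\infty$, and interpolates $\psi''$ between $\psi'$ and $\psi'''$.
\end{proof}

\subsection{Proof of Proposition \ref{linear}}
We regard functions on $\R^d$ as functions of $x'$ with values in spaces of functions of $z$. If an operator-valued symbol on $\R^{d-1}$ has integrable derivatives up to order $d$, then its kernel is $O((1+|x'|)^{-d})$, so the multiplier acts on bounded functions. By scaling, a symbol supported in $\{|\xi|\le2K\}$ whose derivatives of order $i\le d$ are bounded by $MK^{-i}$ has a kernel of $L^1$ norm $\les M$.

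Let $\rho_1:=\rho_0/3$ and $\lambda\in\Sigma$. If $|\lambda|\le\rho_1^2$, take a standard dyadic partition of unity $1=\sum_K\chi_K+\chi_\infty$, where $K$ runs over the numbers $2^i|\lambda|^{1/2}\le\rho_1$, $i\ge0$. The first function is supported in $\{|\xi|\le2K\}$, the other $\chi_K$ in $\{K/2\le|\xi|\le2K\}$, and $\chi_\infty$ in $\{|\xi|\ge\rho_1/2\}$. If $|\lambda|>\rho_1^2$, we only take $\chi_\infty=1$. Let $f_K$ and $f_\infty$ be obtained by applying the multipliers $\chi_K(\lambda+A_{|\xi|^2})^{-1}$ and $\chi_\infty(\lambda+A_{|\xi|^2})^{-1}$ to $F$.

Writing $F=(1-\Delta')^{-n}(1-\Delta')^nF$ with $n$ large, we get from Lemma \ref{high}, for a suitable $m$,
\begin{equation}\label{finfty}
\|f_\infty\|_{C^8}\les(1+|\lambda|)^C\|F\|_{C^{m-1}} .
\end{equation}
On the support of $\chi_K$, Lemma \ref{low} applies with $\sigma_0=|\xi|^2$ and $\rho\sim K$. By Cauchy's estimates in $\sigma$, each $\xi$-derivative costs a factor $K^{-1}$. For any decomposition $F=F_0+\Div j$ we therefore have
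\begin{equation}\label{fK}
\begin{aligned}
X(f_K)+K\,Z(f_K)&\les K^{-1}\|F_0\|_{C^3}+\|j\|_{C^3},\\
Y(f_K)&\les\frac K{|\lambda|+K^3}\big(K^{-1}\|F_0\|_\infty+\|j\|_\infty\big).
\end{aligned}
\end{equation}
(The tangential part of $\Div j$ is treated like $F_0$, its symbol being $O(K)$.)

Set $f^\lambda:=\sum_Kf_K+f_\infty$ and let $|\lambda|\le1$. For $F=\Div j$, summation gives
\[
X(f^\lambda)\les\log\tfrac2{|\lambda|}\,\|j\|_{C^m},\qquad
Y(f^\lambda)\les|\lambda|^{-\frac23}\|j\|_\infty+\|j\|_{C^m},\qquad
Z(f^\lambda)\les|\lambda|^{-\frac12}\|j\|_{C^m}.
\]
If instead $\|F\|_{(\alpha)}+\|F\|_{C^m}\le1$, we use \eqref{fK} with
\[
F_0=e^{K^{-2}\Delta}F,\qquad j=-\int_0^{K^{-2}}\nabla e^{\tau\Delta}F\ud\tau .
\]
Since $\alpha<1$, we have $K^{-1}\|F_0\|_{C^3}+\|j\|_{C^3}\les K^{\alpha-1}$, and summation gives
\[
X(f^\lambda)\les|\lambda|^{\frac{1+\alpha}2-1},\qquad Y(f^\lambda)\les|\lambda|^{\frac\alpha3-1},\qquad Z(f^\lambda)\les|\lambda|^{\frac\alpha2-1}.
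\]
If $F$ is periodic, then $f_K$ does not depend on $x'$ because $2K<2\pi$. In that case $Y(f^\lambda)\les\|F\|_{C^{m-1}}$.

The function $f^\lambda$ solves $(\lambda-\Delta L)f^\lambda=F$ and does not depend on the partition. It is thus holomorphic in the interior of $\Sigma$, and coincides with $(\lambda-\Delta L)^{-1}F$ for large $|\lambda|$. Consequently
\[
e^{t\Delta L}F=\frac1{2\pi i}\int_{\Gamma}e^{\lambda t}f^\lambda\ud\lambda,
\]
where $\Gamma$ is the boundary of $\{|\arg\lambda|\le\frac{2\pi}3,\ |\lambda|\ge\frac1t\}$. For $t\ge1$ a bound $|\lambda|^{a-1}$ on $f^\lambda$ gives $t^{-a}$, the logarithm gives $t^{-1}\log\la t\ra$, and by \eqref{finfty} the part $|\lambda|\ge1$ is exponentially small. For $t\le1$ all the claims follow from $\|e^{t\Delta L}F\|_{C^8}\les\|F\|_{C^8}$. \qed

\section{The main relaxation estimate}\label{sec:relax}

In this section we prove Theorem \ref{stab}. Let $u$ be a solution with $|u|\le2$ on $[0,T]$. Suppose that for $t\in[1,T]$ there is a bounded function $h(t,\cdot)$ such that
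\begin{equation}\label{adm}
U(t,x',y):=u(t,x',y+h(t,x'))\quad\text{satisfies}\quad U(t,x',0)=0,\quad\|U-v\|_{C^1}\le\tfrac1{10}.
\end{equation}
Then the zero set of $u$ is the graph of $h$, and $U_y\ge\frac12$ at $y=0$. By Lemma \ref{local}(a) and implicit differentiation, all spatial derivatives of $U$, $\nabla h$ and $h_t$ are bounded independently of $T$. Set
\[
q:=\nabla h,\qquad s:=\sqrt{1+|q|^2},\qquad r:=\frac ys,\qquad\kappa:=\nabla'\cdot\frac qs,\qquad\beta:=\frac{q\cdot\nabla s}{s^2},
\]
and define the profiles
\[
V_0:=v(r),\qquad V_1:=\frac\kappa{3\sqrt2}v^2(r)-\frac\beta2r^2v'(r),\qquad
B:=V_0+V_1-v(y)-\frac{\Delta'h}{3\sqrt2}v^2(y).
\]
They all vanish at $y=0$. The function $B$ depends smoothly on $(q,\nabla q,y)$ and vanishes to second order at $(q,\nabla q)=0$. Our unknown is
\[
f:=U-v-hv'-B .
\]
Its decomposition \eqref{split}, with $y$ in place of $z$, consists of the same height $h$ and of the remainder $\psi=U-V_0-V_1$. We write $X,Y,Z$ for $X(f),Y(f),Z(f)$.

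\begin{lemma}\label{structure}
If $\epsilon:=X+Y+Z\le1$, then
\begin{equation}\label{eqf}
f_t=\Delta Lf+\Div j,\qquad\text{where }\|j\|_\infty\les\epsilon X\text{ and }\|j\|_{C^k}\les1\text{ for every }k.
\end{equation}
Moreover $\|\nabla\mu\|_\infty+\|h_t\|_\infty\les X$, $\|U-v\|_{C^1}\les\epsilon$ and $\|U-V_0\|_\infty\les Z+(XY)^{1/2}$.
\end{lemma}
\begin{proof}
By definition and by interpolation,
\begin{equation}\label{basic}
|q|\le Y,\qquad|\nabla q|^2\les XY,\qquad|\nabla^kq|\les X\quad(2\le k\le7),\qquad|\psi|\le\min(Z,|y|X).
\end{equation}
This gives the last two claims. In the new variables the Laplacian is
\[
\Delta_h=\Delta'-(2q\cdot\nabla'+\nabla'\cdot q)\partial_y+s^2\partial_y^2=\Div(A\nabla\,\cdot),\qquad
A:=\begin{pmatrix}I&-q\\-q^T&s^2\end{pmatrix},
\]
and the chemical potential is $M:=-\Delta_hU+G'(U)$.

\emph{Step 1: Comparison of $M$ with $Lf$.} Since $\nabla'\partial_yV_0=-s^{-2}(v'(r)+rv''(r))\nabla s$ and $s^{-1}\nabla'\cdot q=\kappa+\beta$, we have
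\[
-\Delta_hV_0+G'(V_0)=\kappa v'(r)-\beta\big(v'(r)+2rv''(r)\big)-\Delta'V_0 .
\]
On the other hand, \eqref{ident} gives
\begin{align*}
(-s^2\partial_y^2+G''(V_0))V_1&=\tfrac{\sqrt2}3\kappa-\kappa v'(r)+\beta\big(v'(r)+2rv''(r)\big),\\
Lf&=L\psi+\tfrac{\sqrt2}3\Delta'h-\tfrac1{3\sqrt2}v^2(\Delta')^2h .
\end{align*}
In particular $\|\nabla Lf\|_{C^3}\les X$, and $N:=M-Lf$ equals
\begin{align*}
N={}&\tfrac{\sqrt2}3(\kappa-\Delta'h)-\Delta'B+(2q\cdot\nabla'+\nabla'\cdot q)\partial_yV_1\\
&-(\Delta_h-\Delta)\psi+3(V_0^2-v^2)\psi+3V_0(V_1+\psi)^2+(V_1+\psi)^3 .
\end{align*}
We claim that
\begin{equation}\label{N}
\|\nabla N\|_{C^3}\les\epsilon X .
\end{equation}
The first term of $N$ does not depend on $y$. Hence every derivative of order one to four of the first line is a sum of products of at least two of the factors $q,\nabla q,\dots,\nabla^7q$, carrying at least two derivatives in total, with bounded coefficients. By \eqref{basic} such products are $O(\epsilon X)$.

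The term $(\Delta_h-\Delta)\psi$ contains only derivatives of $\psi$, with coefficients $O(\epsilon)$. The factor $V_0^2-v^2$ and its derivatives are $O(\epsilon e^{-|y|/2})$, which we combine with $|\psi|\le|y|X$. For the last two terms we use, for $1\le k\le4$,
\[
|V_1+\psi|\les(XY)^{\frac12}+\min(Z,|y|X),\quad
|\nabla^k(V_1+\psi)|\les(XY)^{\frac12}e^{-\frac{|y|}2}+X,\quad
|\nabla^kV_0|\les e^{-\frac{|y|}2}.
\]
This proves \eqref{N}. It follows that $\|\nabla M\|_{C^3}\les X$, and so $\|\nabla\mu\|_\infty\les X$.

\emph{Step 2: The equation for $f$.} Equation \eqref{CH} reads $U_t-h_tU_y=\Delta_hM$. At $y=0$ we have $U_t=0$, hence $\|h_t\|_{C^2}\les\|\nabla M\|_{C^3}\les X$.

The function $B_1:=B-\frac1{3\sqrt2}(\kappa-\Delta'h)$ decays exponentially in $y$. Thus
\begin{equation}\label{BW}
B=\Div W,\qquad W:=\Big(\frac1{3\sqrt2}\Big(\frac qs-q\Big),\ \int_{-\infty}^yB_1\Big),
\end{equation}
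where $W$ is a smooth function of $(q,\nabla q,y)$ vanishing to second order at $(q,\nabla q)=0$, uniformly in $y$. In particular $|W_t|\les\epsilon\|h_t\|_{C^2}$. Since $U_t=f_t+h_tv'+B_t$, we obtain \eqref{eqf} with
\[
j:=\nabla N+(A-I)\nabla M+h_t(U-v)e_d-W_t .
\]
Each term is $O(\epsilon X)$. The bounds on $\|j\|_{C^k}$ follow from the remark after \eqref{adm}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stab}]
\emph{Step 1: The time $t=1$.} By Lemma \ref{local}(b), condition \eqref{adm} holds at $t=1$, and $\|h(1)\|_{C^k}+\|f(1)\|_{C^k}\les\delta$ for every $k$. The difference $f(1)-(u_0-v)$ is the divergence of a field of size $O(\delta)$. This follows from \eqref{BW} and from
\[
u(1)-u_0=\Div\int_0^1\nabla\mu\ud t,\qquad U-u=\partial_y\int_y^{y+h}u\ud z,\qquad hv'=\partial_y(hv),
\]
since $\|\nabla\mu(t)\|_\infty\les\delta t^{-3/4}$ for $t\le1$. As $\alpha<1$, we deduce $\|f(1)\|_{(\alpha)}\les\delta$.

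\emph{Step 2: Continuation.} Let
\[
\cS=\cS(T):=\sup_{1\le t\le T}\ t^{\frac{1+\alpha}2}X(t)+t^{\frac\alpha3}Y(t)+t^{\frac\alpha2}Z(t).
\]
If $\cS(T)$ is small, so is $\|U-v\|_{C^1}$. By Lemma \ref{local} and the implicit function theorem, the solution and \eqref{adm} then persist beyond $T$, and $\cS$ is continuous. It is therefore enough to show that $\cS\les\delta+\cS^{3/2}$ as long as $\cS$ is small.

Fix $\gamma$ with $\frac{1+\alpha}2<\gamma<\min(1,\frac{1+\alpha}2+\frac\alpha3)$. Lemma \ref{structure} and \eqref{interp} with small $\theta$ give
\[
\|j(\tau)\|_\infty\les\cS^2\tau^{-\frac{1+\alpha}2-\frac\alpha3},\qquad\|j(\tau)\|_{C^m}\les\cS^{\frac32}\tau^{-\gamma}.
\]
We apply Proposition \ref{linear} to $f(t)=e^{(t-1)\Delta L}f(1)+\int_1^te^{(t-\tau)\Delta L}\Div j(\tau)\ud\tau$ and find
\begin{align*}
X(t)&\les\delta t^{-\frac{1+\alpha}2}+\cS^{\frac32}t^{-\gamma}\log^2\la t\ra,\qquad
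Z(t)\les\delta t^{-\frac\alpha2}+\cS^{\frac32}t^{\frac12-\gamma},\\
Y(t)&\les\delta t^{-\frac\alpha3}+\cS^{\frac32}t^{-\gamma}\log\la t\ra+\cS^2\int_1^t(t-\tau)^{-\frac13}\tau^{-\frac{1+\alpha}2-\frac\alpha3}\ud\tau .
\end{align*}
The hypothesis $\alpha\ge\frac13$ enters only now. It gives $\frac{1+\alpha}2\ge\frac23$, so the last integral is at most
\[
\int_0^t(t-\tau)^{-\frac13}\tau^{-\frac23-\frac\alpha3}\ud\tau\les t^{-\frac\alpha3}.
\]
Hence $\cS\les\delta+\cS^{3/2}$. For small $\delta$ the solution is thus global and $\cS(\infty)\les\delta$. The estimates \eqref{rates} follow from Lemma \ref{structure}, the one for $h$ by integrating $|h_t|\les X$.

In the periodic case, Proposition \ref{linear}(iii) gives instead $Y(t)\les\delta t^{-1}+\cS^{3/2}t^{-\gamma}\log\la t\ra$. The argument then closes for every $\alpha\in(0,1)$ and yields $Y(t)\les\delta t^{-\alpha/2}$. Since $|h(t,x')-h(t,0)|\les Y(t)$, the last claim follows.
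\end{proof}

\section{The instability}\label{sec:inst}

We now prove Theorem \ref{instab}. Fix $0<\alpha<\frac13$, let $\e:=\frac1{100}\min(\alpha,1-3\alpha)$, and for large $R$ set
\[
\delta:=R^{-\alpha},\qquad g:=\frac\delta R,\qquad\ell:=g^{-\frac12},\qquad T:=\ell^3R^\e,\qquad\vt:=R^{-3\e}.
\]
Here $\ell$ is the unstable wavelength and $\ell^3$ is the corresponding time scale. The number $\vt$ dominates all relative errors below, since
\begin{equation}\label{param}
\delta+\ell^{-\frac18}+\ell R^{-1}+TR^{\e-2}\les\vt .
\end{equation}
Fix a smooth radial function $0\le\chi\le1$, supported in $B_2\subset\R^d$ and equal to $1$ on $B_1$, and let $\chi_R(x'):=\chi(x'/R,0)$.

\subsection{A supersaturated front}
We first construct a solution whose chemical potential is close to $-gz$ near the origin. It is odd in $z$, so its front does not move.

\begin{lemma}\label{back}
For large $R$ there is a solution $\bar u=v+b$ of \eqref{CH} on $[0,T]$ such that $b$ is odd in $z$, the datum $b_0:=b(0)$ satisfies
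\begin{equation}\label{b0}
|\nabla^kb_0|\les\delta e^{-\frac{|x|}{2R}}\quad\text{for all }k\ge0,\qquad
|L_0b_0+g\chi_Rz|\les\vt g|z|+\frac gRz^2,
\end{equation}
and on $[0,T]$
\begin{equation}\label{b}
|b|\les\delta,\qquad|\nabla b|\les g,\qquad|b-b_0|\les\vt g|z|,\qquad|b_t|\les\vt\ell^{-3}\min(g|z|,1).
\end{equation}
\end{lemma}
\begin{proof}
\emph{Step 1: The datum.} We prescribe the initial chemical potential $\zeta:=-gz\chi(x/R)$, that is, we solve
\begin{equation}\label{ell}
Lb_0+3vb_0^2+b_0^3=\zeta .
\end{equation}
By \eqref{coerc}, $L$ is coercive on the functions of $H^1(\R^d)$ which are odd in $z$. If such a function solves $Lf=F$, testing with $e^{-4c|x-x_0|}f$ for a small $c>0$ and using interior regularity gives
\[
|f(x_0)|\les\sup_xe^{-c|x-x_0|}|F(x)|.
\]
Hence, on odd functions, $L^{-1}$ is bounded uniformly in large $R$ for the norm $\|\cdot/\varpi\|_\infty$, where $\varpi:=g(1+|z|)e^{-|x|/R}$. We have $|\nabla^k\zeta|\les\varpi\les\delta e^{-|x|/(2R)}$. The contraction principle and interior regularity thus give an odd solution of \eqref{ell} with $|\nabla^kb_0|\les\varpi$ for all $k$.

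The function $\nabla'b_0$ is odd and solves $L\nabla'b_0=\nabla'\zeta-(6vb_0+3b_0^2)\nabla'b_0$. So $\nabla' b_0$ and its derivatives are $O(\varpi/R)$, and by oddness $|\Delta'b_0|\les g|z|/R$. Next,
\[
(2-\Delta)\partial_zb_0=\partial_z\big(\zeta+3\sqrt2v'b_0-3vb_0^2-b_0^3\big)=O\big(g+\delta\|\partial_zb_0\|_\infty\big),
\]
whence $|\nabla b_0|\les g$ and $|b_0|\les g|z|$. The second estimate in \eqref{b0} now follows from \eqref{ell}.

\emph{Step 2: The evolution.} By uniqueness, $b$ stays odd. We have $b_t(0)=\Delta\zeta$, and $f:=b_t-\Delta\zeta$ solves
\[
f_t=\Delta Lf+\Div(j_0+j_1),\quad f(0)=0,\qquad j_0:=\nabla L\Delta\zeta,\quad j_1:=3\nabla\big((2vb+b^2)b_t\big).
\]
Since $\Delta\zeta$ is odd and $|\nabla^k\zeta|\les gR^{1-k}$, we have $\|j_0\|_{C^m}\les gR^{-2}$. Let
\[
\mathcal Q(t):=\|\nabla b_t\|_\infty+R^{-1}\|b_t\|_\infty,
\]
so that $\mathcal Q(0)\les gR^{-2}$. As long as $t\le T$ and $\mathcal Q\le gR^{\e-2}$, the estimates \eqref{b} hold by \eqref{param} and oddness. They give $\|j_1\|_\infty\les\delta\mathcal Q\le\delta R^\e gR^{-2}$. Since $\delta R^\e$ is a negative power of $R$, Lemma \ref{local}(a) and \eqref{interp} with small $\theta$ yield $\|j_1\|_{C^m}\les gR^{-2}$.

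For odd $f$ one has $h=0$ and $\psi=f$ in \eqref{split}. Proposition \ref{linear}(ii) and $T\le R^2$ therefore give $\mathcal Q\les gR^{-2}\log^2R$. For large $R$ this improves the assumed bound, which thus holds on all of $[0,T]$.
\end{proof}

\subsection{The energy and dissipation estimates}
Let $u$ be a second solution, with $u_0-v\in\bigcap_kH^k$ and $\|u_0\|_{C^k}\les1$ for all $k$. Denote by $\bar\mu$ the chemical potential of $\bar u$, and set $w:=u-\bar u$ and $\nu:=\mu-\bar\mu$, so that $w_t=\Delta\nu$. The relative energy, the dissipation and the squared distance are
\[
\F:=\int\tfrac12|\nabla w|^2+G(u)-G(\bar u)-G'(\bar u)w\ud x,\qquad D:=\|\nabla\nu\|_2^2,\qquad H:=\|w\|_{\dot H^{-1}}^2 .
\]
We assume $H(0)<\infty$. By Lemma \ref{local}(c), $H$ and $\F$ are then continuously differentiable, with
\begin{equation}\label{diff}
\frac{\ud H}{\ud t}\le2\sqrt{HD},\qquad\frac{\ud\F}{\ud t}=-D+\int b_t\,(3\bar uw^2+w^3)\ud x .
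\end{equation}

\begin{proposition}\label{relations}
Let $\eta>0$ be small and let $R$ be large depending on $\eta$. Assume that $\dist(u(t))\le\eta^3$ on $[0,T]$. Then, at every time at which $\F\le0$, we have $|\F|\les\ell^{-3}H$ and
\begin{align}
2|\F|&\le(1+C\sqrt\eta)\sqrt{HD}+C\vt\ell^{-3}H,\label{virial}\\
\frac{\ud\F}{\ud t}&\le-D+C\vt\ell^{-6}H.\label{dF}
\end{align}
The constants do not depend on $\eta$ or $R$.
\end{proposition}

We work at a fixed time, and begin by isolating the effect of $b$. Let $\tilde u:=u-b=v+w$ and
\[
\Theta(x,s):=b\,\big(3v(s-v)^2+(s-v)^3\big)+\tfrac32b^2(s-v)^2,\qquad\partial_s\Theta=3b(s^2-v^2)+3b^2(s-v).
\]
Expanding the polynomial $G$, one finds
\begin{equation}\label{Fsplit}
\F=\E(\tilde u)+\int_{\R^{d-1}}P\ud x',\quad P:=\int_\R\Theta(x,\tilde u)\ud z,\qquad
\nu=-\Delta\tilde u+G'(\tilde u)+\partial_s\Theta(x,\tilde u).
\end{equation}
We also need the derivative of $P$ under vertical translations of $\tilde u$,
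\[
J:=-\int_\R\partial_s\Theta(x,\tilde u)\,\tilde u_z\ud z=\int_\R(\partial_z\Theta)(x,\tilde u)\ud z .
\]

Next we decompose $\tilde u$. We have $\dist(\tilde u)\le2\eta^3$ and $\|\tilde u\|_{C^2}\les1$. By interpolation, near each vertical line $\tilde u$ is within $O(\eta^{3/2})$ of some $v_c$ in $C^1$. The function $a\mapsto\int v_cv_a'\ud z$ is increasing and has a simple zero at $a=c$. By the implicit function theorem there is therefore a unique, smooth $h=h(x')$ with $\int\tilde u\,v_h'\ud z=0$. In other words,
\begin{equation}\label{dec}
\tilde u(x',y+h)=U(x',y)=v(y)+\ffi(x',y),\qquad\int_\R\ffi\,v'\ud y=0,\qquad\|\ffi\|_\infty+\|\nabla h\|_\infty\le\eta .
\end{equation}
We write $\ffi_h:=\ffi(x',z-h)$, so that $w=v_h-v+\ffi_h$. The defining equation of $h$ gives $\min(|h|,1)\les|\int w\,v_h'\ud z|$ and $|\nabla h|\les|\int\nabla'w\,v_h'\ud z|$. Since $w\in\bigcap_kH^k$, it follows that $h\in H^1\cap L^\infty$ and $\ffi\in H^1$.

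By \eqref{gap} and the translation invariance of $E_z$,
\begin{equation}\label{Eflat}
\E(\tilde u)=\tfrac12\|\nabla'\ffi-U_y\nabla h\|_2^2+\mathcal R,\qquad
\mathcal R:=\int\tfrac12\ffi_y^2+\tfrac12(3v^2-1)\ffi^2+v\ffi^3+\tfrac14\ffi^4 .
\end{equation}
From \eqref{coerc} and \eqref{dec} we get $\mathcal R\ges\|\ffi\|_2^2+\|\ffi_y\|_2^2$ and $\|\nabla'\ffi-v'\nabla h\|_2^2=\|\nabla'\ffi\|_2^2+m_0\|\nabla h\|_2^2$. As $|\ffi_y\nabla h|\le\eta|\ffi_y|$, this gives
\begin{equation}\label{Ecoerc}
\E(\tilde u)\ges\|\nabla h\|_2^2+\|\ffi\|_{H^1}^2 .
\end{equation}

The first lemma says that the supersaturation acts on the front as the potential $-g\chi_Rh^2$.

\begin{lemma}\label{potential}
With $\Phi(x'):=\|\ffi(x',\cdot)\|_{L^2(\R)}$, we have
\begin{align}
|P+g\chi_Rh^2|&\les\vt gh^2+\tfrac gR|h|^3+g\big(|h|+|h|^{\frac32}\big)\Phi+\delta\Phi^2,\label{P}\\
|J+2g\chi_Rh|&\les\vt g|h|+\tfrac gRh^2+g\big(1+|h|^{\frac12}\big)\Phi+g\Phi^2.\label{J}
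\end{align}
\end{lemma}
\begin{proof}
Fix $x'$ and let $P_0(c):=\int\Theta(x,v_c)\ud z$, so that $P_0(0)=0$. Since $L_0v_c'=3(v^2-v_c^2)v_c'$,
\[
P_0'(c)=\int(L_0b_0)\,v_c'\ud z-3\int\big((b-b_0)(v_c^2-v^2)+b^2(v_c-v)\big)v_c'\ud z .
\]
The second integral is $O(\vt g|c|)$, because $|b-b_0|+b^2\les\vt g|z|$ and $|v_c-v|\les\min(1,|c|)$. In the first one we use \eqref{b0} and $\int zv_c'\ud z=2c$. The remainder $L_0b_0+g\chi_Rz$ is odd, so it may be integrated against $v_c'-v'$ instead of $v_c'$. This gives
\begin{equation}\label{P0}
|P_0'(c)+2g\chi_Rc|\les\vt g|c|+\tfrac gRc^2 .
\end{equation}
If $\ffi=0$, then $P=P_0(h)$ and $J=P_0'(h)$. In general, for $s$ between $v_h$ and $v_h+\ffi_h$, \eqref{b} gives
\begin{align*}
|\partial_s\Theta(x,s)|&\les g|z|\,|v_h-v|+\delta|\ffi_h|,\\
|\partial_s\partial_z\Theta(x,s)|&\les g\big(|v_h-v|+|z|v'+|\ffi_h|\big).
\end{align*}
We have $\|z(v_h-v)\|_{L^2(\R)}\les|h|+|h|^{3/2}$ and $\|v_h-v\|_{L^2(\R)}\les|h|^{1/2}$. The Cauchy-Schwarz inequality thus bounds $P-P_0(h)$ and $J-P_0'(h)$ by the last two terms of \eqref{P} and \eqref{J}.
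\end{proof}

We now control the front in terms of $H$. For $r\ge1$ let $h_r:=e^{r^2\Delta'}h$. We will use the identity
\begin{equation}\label{hv}
hv'=-w+\ffi_h+\partial_z\Psi,\qquad\Psi:=\int_0^h(v-v_c)\ud c,\qquad\|\Psi\|_2^2\les\|h\|_3^3 .
\end{equation}

\begin{lemma}\label{control}
If $\F\le0$, then
\begin{equation}\label{ctrl}
\|h\|_2^2\les\frac H\ell,\qquad\|h\|_3^3\les\eta H,\qquad
|\F|+\|\nabla h\|_2^2+\|\ffi\|_{H^1}^2\les\frac H{\ell^3},\qquad
\|h_r\|_2^2\les\Big(\frac1r+\frac r{\ell^3}\Big)H .
\end{equation}
\end{lemma}
\begin{proof}
\emph{Step 1: The cubic term.} We claim that
\begin{equation}\label{cubic}
\|h\|_3^3\les\eta H+\|h\|_2^2 .
\end{equation}
Let $\xi:=\operatorname{sign}(h)\,(|h|-A\eta|z|)_+^2$, where $A\ge1$ is a constant to be fixed and $A\eta\le\frac12$. Then $\xi\,(v-v_h)\ge0$. Where $|h|\ge1$, the values of $z$ between $0$ and $h$ give $\int\xi(v-v_h)\ud z\ge c|h|^3$, with $c$ independent of $A$. Moreover $|\int\xi\ffi_h\ud z|\le\eta\int|\xi|\ud z\le|h|^3/A$. Choosing $A=2/c$, we get
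\[
\tfrac c2\|h\|_3^3-c\|h\|_2^2\le-\int\xi w\ud x\le\sqrt H\,\|\nabla\xi\|_2 .
\]
Since $|\nabla\xi|\les\eta|h|$ and $\xi$ vanishes for $|z|\ge|h|/(A\eta)$, we have $\|\nabla\xi\|_2^2\les\eta\|h\|_3^3$. This proves \eqref{cubic}.

\emph{Step 2: Low frequencies.} We test \eqref{hv} with $\xi:=e^{-|z|/r}e^{r^2\Delta'}h_r$. The left-hand side is $\ges\|h_r\|_2^2$, while $\|\nabla\xi\|_2^2\les r^{-1}\|h_r\|_2^2$ and $\|\xi\|_2^2\les r\|h_r\|_2^2$. With \eqref{cubic} we obtain
\begin{equation}\label{hr}
\|h_r\|_2^2\les r^{-1}\big(H+\|h\|_2^2\big)+r\|\ffi\|_2^2 .
\end{equation}

\emph{Step 3: Conclusion.} By \eqref{P}, Young's inequality, \eqref{cubic} and \eqref{Ecoerc},
\[
\int|P|\ud x'\les g\|h\|_2^2+\big(\tfrac gR+g^{\frac32}\big)\|h\|_3^3+(g^{\frac12}+\delta)\|\ffi\|_2^2
\les\ell^{-2}\|h\|_2^2+\ell^{-3}H+\vt\,\E(\tilde u).
\]
Since $\F\le0$, we have $|\F|+\E(\tilde u)=-\int P\ud x'$, and so
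\begin{equation}\label{Eh}
|\F|+\E(\tilde u)\les\ell^{-2}\|h\|_2^2+\ell^{-3}H .
\end{equation}
Combining $\|h-h_r\|_2\les r\|\nabla h\|_2$ with \eqref{hr}, \eqref{Ecoerc} and \eqref{Eh} gives
\[
\|h\|_2^2\les\Big(\frac{r^2}{\ell^2}+\frac1r\Big)\|h\|_2^2+\Big(\frac{r^2}{\ell^3}+\frac1r\Big)H .
\]
Taking for $r$ a small multiple of $\ell$ proves the first estimate in \eqref{ctrl}. The others follow from \eqref{cubic}, \eqref{Eh} and \eqref{hr}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{relations}]
The bound on $|\F|$ is part of \eqref{ctrl}. Since $\int|z|(v_h-v)^2\ud z\les h^2$, \eqref{b} and \eqref{ctrl} give
\[
\int|b_t|w^2\ud x\les\vt\ell^{-3}\big(g\|h\|_2^2+\|\ffi\|_2^2\big)\les\vt\ell^{-6}H ,
\]
so that \eqref{dF} follows from \eqref{diff}.

To prove \eqref{virial}, we compute the variation of $\F$ when the front is moved by the high frequency part of $h$. Let
\[
r:=\ell^{\frac54},\qquad k:=h-h_r,\qquad I:=-\int\nu\,k\,\tilde u_z\ud x .
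\]
We have $\|k\|_q\le2\|h\|_q$ for every $q$, $\|\nabla h_r\|_\infty\le\eta$ and $\|k\|_\infty\les r$. By \eqref{ctrl},
\begin{equation}\label{hrsmall}
\|h_r\|_2\les\ell^{-\frac58}\sqrt H,\qquad\|\nabla h_r\|_2\les r^{-1}\|h\|_2\les\ell^{-\frac74}\sqrt H,\qquad r\|\ffi\|_2\les\ell^{-\frac14}\sqrt H .
\end{equation}

\emph{Step 1: We show that $I\le2\F+C\vt\ell^{-3}H$.} By \eqref{Fsplit} and an integration by parts,
\[
I=I_0+\int kJ\ud x',\qquad I_0:=-\int\tilde u_z\,\nabla'\tilde u\cdot\nabla k\ud x=-\int U_y\nabla k\cdot(\nabla'\ffi-U_y\nabla h).
\]
Subtracting twice \eqref{Eflat}, we find
\[
I_0-2\E(\tilde u)=-\|\nabla'\ffi\|_2^2-2\mathcal R+\int U_y\nabla'\ffi\cdot\nabla(h+h_r)-\int U_y^2\,\nabla h\cdot\nabla h_r .
\]
In the third term $U_y$ can be replaced by $\ffi_y$, because $\int v'\nabla'\ffi\ud y=0$. In the fourth we use $U_y^2\le2(v')^2+2\ffi_y^2$. Hence, for small $\eta$,
\[
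I_0-2\E(\tilde u)\le-(c-C\eta)\|\ffi\|_{H^1}^2+C\|\nabla h\|_2\|\nabla h_r\|_2\le C\ell^{-\frac14}\ell^{-3}H .
\]
The leading terms of \eqref{P} and \eqref{J} contribute $2g\chi_Rhh_r$ to $kJ-2P$. By H\"older's inequality,
\begin{align*}
\int|kJ-2P|\ud x'&\les g\|h\|_2\|h_r\|_2+\vt g\|h\|_2^2+\tfrac gR\|h\|_3^3
+g\big(\|h\|_2+\|h\|_3^{\frac32}\big)\|\ffi\|_2+(gr+\delta)\|\ffi\|_2^2\\
&\les\big(\ell^{-\frac18}+\vt+\ell R^{-1}+\ell^{-\frac12}+\ell^{-\frac34}+\delta\big)\ell^{-3}H .
\end{align*}
In view of \eqref{param} and \eqref{Fsplit}, the claim follows.

\emph{Step 2: We show that $|I|\le(1+C\sqrt\eta)\sqrt{HD}$.} We have $|I|\le\sqrt D\,\|k\tilde u_z\|_{\dot H^{-1}}$, and by \eqref{hv}
\[
k\tilde u_z=kv'+\partial_z(kw)=(1-e^{r^2\Delta'})(-w+\ffi_h+\partial_z\Psi)+\partial_z(kw).
\]
The operator $1-e^{r^2\Delta'}$ has norm at most $1$ on $\dot H^{-1}$, and norm $\les r$ from $L^2$ to $\dot H^{-1}$. Moreover,
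\[
\|kw\|_2\le\|k(v_h-v)\|_2+\|k\|_\infty\|\ffi\|_2\les\|h\|_3^{\frac32}+r\|\ffi\|_2 .
\]
Therefore, by \eqref{ctrl} and \eqref{hrsmall}, for $R$ large depending on $\eta$,
\[
\|k\tilde u_z\|_{\dot H^{-1}}\le\sqrt H+C\big(\|h\|_3^{\frac32}+r\|\ffi\|_2\big)\le(1+C\sqrt\eta)\sqrt H .
\]
Since $\F\le0$, the two steps give \eqref{virial}.
\end{proof}

\subsection{The ODE argument}

\begin{proof}[Proof of Theorem \ref{instab}]
\emph{Step 1: The datum.} Fix a non-zero, smooth, compactly supported $\theta_0$ on $\R^{d-1}$ with $\int\theta_0=0$ and $m_0\|\nabla\theta_0\|_2^2\le\|\theta_0\|_2^2$. The last condition is achieved by a dilation. Set
\[
\theta(x'):=\ell^{-3}\theta_0(x'/\ell),\qquad u_0:=v+b_0+\theta v' .
\]
By \eqref{b0}, $u_0$ satisfies the pointwise bound in the statement. For large $R$ we have $\chi_R=1$ on the support of $\theta$. There, \eqref{P0} gives $\int(6b_0v+3b_0^2)(v')^2\ud z=P_0''(0)=-2g+O(\vt g)$. Since $L_0v'=0$, it follows that
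\[
\F(0)=\tfrac{m_0}2\|\nabla\theta\|_2^2-\big(g+O(\vt g+\ell^{-3})\big)\|\theta\|_2^2\le-\tfrac g4\|\theta\|_2^2 .
\]
The Fourier transform of $v'$ is bounded and $\theta_0$ has mean zero. Hence
\[
H(0)\les\int_{\R^{d-1}}\frac{|\hat\theta(\xi)|^2}{|\xi|}\ud\xi\les\ell\|\theta\|_2^2 .
\]
As $\|\theta\|_2^2\sim\ell^{d-7}$, there is $\Lambda_0>0$ independent of $R$ such that
\begin{equation}\label{start}
-\ell^3\F(0)\ge\Lambda_0H(0),\qquad|\F(0)|\ges R^{-8}.
\end{equation}

\emph{Step 2: A polynomial upper bound.} Let $\eta>0$ be a small number to be chosen, and assume by contradiction that $\dist(u(t))\le\eta^3$ for all $t\le T$ in the interval of existence. Then $|u|\le2$, so $u$ exists on $[0,T]$ and Proposition \ref{relations} applies. By Lemma \ref{local}(c) and \eqref{gap},
\[
\int_0^TD\ud t\les\E(u_0)+\E(\bar u(0))\les R^d .
\]
With \eqref{diff} and $T\le R^2$, this gives $H(T)\les R^{d+2}$.

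\emph{Step 3: Growth.} Let $\gamma:=C\sqrt\eta$ be the constant in \eqref{virial}; we may assume $\gamma\le\frac1{10}$. Set
\[
\tau:=\frac t{\ell^3}\in[0,R^\e],\qquad\Lambda:=-\frac{\ell^3\F}H,\qquad Q:=\ell^3\sqrt{\frac DH}.
\]
As long as $\F<0$ (which implies $H>0$), the relations \eqref{diff}, \eqref{virial} and \eqref{dF} give
\[
2\Lambda\le(1+\gamma)Q+C\vt,\qquad
\frac{\ud\Lambda}{\ud\tau}\ge Q(Q-2\Lambda)-C\vt,\qquad
\frac{\ud}{\ud\tau}\log|\F|\ge\frac{Q^2-C\vt}\Lambda .
\]
While $\Lambda\ge R^{-5\e/4}$, we have $C\vt\le\gamma\min(\Lambda,\Lambda^2)$ for large $R$. Then $Q\ge(2-3\gamma)\Lambda$, and since $Q\mapsto Q(Q-2\Lambda)$ is increasing for $Q\ge\Lambda$,
\[
\frac{\ud\Lambda}{\ud\tau}\ge-7\gamma\Lambda^2,\qquad\frac{\ud}{\ud\tau}\log|\F|\ge\Lambda .
\]
By \eqref{start}, the first inequality gives $\Lambda\ge\Lambda_0/(1+7\gamma\Lambda_0\tau)\ges R^{-\e}$, and the second shows that $|\F|$ increases. Hence the conditions $\F<0$ and $\Lambda\ge R^{-5\e/4}$ persist on all of $[0,T]$. Integrating the second inequality, we obtain
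\[
R^{-8}\,(7\gamma\Lambda_0R^\e)^{\frac1{7\gamma}}\les|\F(T)|\les H(T)\les R^{d+2}.
\]
If $\eta$ is fixed so small that $\e/(7\gamma)>d+10$, this is false for large $R$. The theorem follows with $\eta_0:=\eta^3$.
\end{proof}

It remains to deduce the main theorem.

\begin{proof}[Proof of Theorem \ref{main}]
(i) For $p\le3d$ we have $\|f\|_{(1/3)}\les\|f\|_{3d}+\|f\|_\infty\les\|f\|_{\mathcal X_p}$. We apply Theorem \ref{stab} with $\alpha=\frac13$. Choosing $c=h(t,x')$ in \eqref{dist}, we get from \eqref{rates} that $\dist(u(t))\les\delta t^{-1/9}$ for $t\ge1$. For $t\le1$ we use Lemma \ref{local}(b).

(ii) Choose $\alpha\in(\frac dp,\frac13)$. Let $\eta_0$ and the solutions $u^R$, with data $v+f^R$, be given by Theorem \ref{instab}. Then $\|f^R\|_{\mathcal X_p}\les R^{d/p-\alpha}\to0$. Let $\mathcal U$ be the set of all $f\in\mathcal X_p$ such that the solution with datum $v+f$ satisfies $\dist(u(t))>\eta_0$ at some time. It is open by continuous dependence.

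To prove that $\mathcal U$ is dense, it suffices to show that for every $f\in\mathcal X_p$ and every large $R$, one of the functions $f+f^R(\cdot-ne_1)$, $n\in\mathbb N$, belongs to $\mathcal U$. Suppose not. After a translation, the solutions $u^n$ with data $v+f^R+f(\cdot+ne_1)$ satisfy $\dist(u^n(t))\le\eta_0$ at all times, so they are global and bounded by $2$. Since $f$ vanishes at infinity, Lemma \ref{local}(d) gives $u^n\to u^R$ locally uniformly.

Fix $t>0$ and $x'$, and choose $c_n$ with $|u^n(t)-v_{c_n}|\le\eta_0+\frac1n$ on $B_1(x')\times\R$. The sequence $c_n$ is bounded, because $u^R(t)\to\pm1$ as $z\to\pm\infty$. Passing to the limit along a subsequence, we find $\dist(u^R(t))\le\eta_0$ for all $t>0$. This contradicts Theorem \ref{instab}.
\end{proof}

\end{document}
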